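\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rd}{\mathbb{R}^d}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\D}{\mathrm{d}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\veps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\Ren}{\mathcal{R}}
\newcommand{\KL}{\mathsf{KL}}
\newcommand{\cpi}{C_{\mathsf{PI}}}
\newcommand{\clsi}{C_{\mathsf{LSI}}}
\newcommand{\ckls}{C_{\mathsf{KLS}}}
\newcommand{\hs}{\mathrm{HS}}
\newcommand{\fl}{\mathsf{fl}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\inner}[1]{\langle #1\rangle}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cov}{cov}
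\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\Div}{div}

\title{Learning under Logconcave Distributions at the Gaussian Rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study supervised learning when the covariates follow an arbitrary logconcave distribution in $\Rd$. Under the Gaussian, Lipschitz functions and halfspaces are $\veps$-close to polynomials of degree $\poly(1/\veps)$, which gives learning guarantees of order $d^{\poly(1/\veps)}$. Under a logconcave distribution the required degree can be exponential in a power of $1/\veps$, and the known guarantees are doubly exponential. We show that the Gaussian rate holds nevertheless. Our first main result is that, under every isotropic logconcave distribution, all $1$-Lipschitz functions lie within $\veps$ of one linear space of dimension $(d/\veps)^{O(1/\veps^2)}$. This gives the Gaussian bounds for metric entropy, for Lipschitz regression, and for learning sets of bounded surface area. Our second result is an algorithm that agnostically learns any function of $m$ halfspaces, under an unknown logconcave distribution, to error $\mathsf{opt}+\veps$ in time $d^{\poly(m/\veps)}$.

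The first result rests on the R\'enyi-order boosting that Kook and Vempala used for sampling. We run their argument with the log-Sobolev inequality of the evolving law in place of that of the target. It follows that the Langevin diffusion started at a typical point mixes in $\chi^2$ in time $O(\log d)$, and this bounds the number of low frequencies.
\end{abstract}

\tableofcontents

\section{Introduction}

We study the complexity of learning a function from noisy examples whose covariates are drawn from an \emph{arbitrary} logconcave distribution $\mu$ on $\Rd$. This class contains the Gaussian, products of exponentials, and the uniform distribution over every convex body. It is the standard test of whether a Gaussian learning guarantee comes from geometry or from special features of the Gaussian.

We consider two problems. In \emph{Lipschitz regression}, we observe $f(X)$ plus noise for an unknown $1$-Lipschitz $f$, and we must estimate $f$ in $L^2(\mu)$. In \emph{agnostic learning}, we observe pairs $(X,Y)$ with $X\sim\mu$ and arbitrary labels $Y\in\{\pm1\}$. We must output $h$ with $\err(h):=\P(h(X)\neq Y)\leq\mathsf{opt}+\veps$, where $\mathsf{opt}$ is the least error in a given class, such as halfspaces. For Gaussian $\mu$, both problems are solved at cost $d^{\poly(1/\veps)}$. Is the same true for every logconcave $\mu$?

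We answer this question affirmatively, for the sample complexity of Lipschitz regression and for the running time of learning halfspaces. In both cases we replace polynomials by features adapted to $\mu$.

\subsection{Background and results}

\subsubsection{Lipschitz functions and sets of bounded surface area}

\paragraph{The Gaussian case.}
Truncating the Hermite expansion of a $1$-Lipschitz function at degree $1/\veps^2$ changes it by at most $\veps$ in $L^2$. So the whole class is $\veps$-close to a space of dimension $d^{O(1/\veps^2)}$. Klivans, O'Donnell, and Servedio \cite{KOS08} proved the analogous statement for sets of Gaussian surface area $\Gamma$, with degree $O(\Gamma^2/\veps^4)$, and deduced that these sets are agnostically learnable.

\paragraph{The limits of polynomials.}
Bizeul and Klartag \cite{BK25} studied Lipschitz regression under logconcave distributions. They proved sharp entropy estimates for Lipschitz functions in the Gaussian case. They also obtained the minimax risk, of order $\log d/\log N$ from $N$ samples over a wide range of $N$, when polynomial approximation under $\mu$ proceeds at the Gaussian rate. This hypothesis fails already for the two-sided exponential law on $\R$, where the error at degree $k$ decays only logarithmically in $k$ \cite{Lub07}. Their work thus leaves open whether exponential tails make the Lipschitz class larger, or only make polynomials a poor basis.

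\paragraph{Approximation at the Gaussian rate (\S\ref{sec:approx}).}
We show that only the basis is at fault. Say that $c:\Rd\to\{\pm1\}$ has \emph{surface area at most $\Gamma$} if
\[
\mu\{x:\dist(x,\{c\neq c(x)\})\leq r\}\leq\Gamma r\qquad\text{for all }r>0\,.
\]
For isotropic logconcave $\mu$, any function of $m$ halfspaces has surface area at most $2m$.

\begin{thm}[Low-dimensional approximation]\label{thm:approx}
Let $\mu$ be an isotropic logconcave distribution on $\Rd$, $\veps\in(0,1/2)$, and $\Gamma\geq1$.
\begin{enumerate}
\item[(a)] There is a linear space $W$ of dimension at most $(d/\veps)^{C/\veps^2}$ such that every $1$-Lipschitz function is within $\veps$ of $W$ in $L^2(\mu)$.
\item[(b)] There is a linear space $W$ of dimension at most $(d/\veps)^{C\Gamma^2\veps^{-2}\log(1/\veps)}$ such that every $c$ of surface area at most $\Gamma$ is within $\veps$ of $W$ in $L^1(\mu)$.
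\end{enumerate}
\end{thm}

\begin{cor}\label{cor:learning}
Let $\mu$ be a known isotropic logconcave distribution.
\begin{enumerate}
\item[(i)] The logarithm of the $\veps$-covering number in $L^2(\mu)$ of the mean-zero $1$-Lipschitz functions is at most $(d/\veps)^{C/\veps^2}$.
\item[(ii)] For $d^C\leq N\leq e^d$, a $1$-Lipschitz $f:\Rd\to[-1,1]$ can be estimated from $N$ samples, with conditionally centered noise of variance at most $1$, with squared $L^2(\mu)$-risk $O(\log d/\log N)$.
\item[(iii)] The concepts of surface area at most $\Gamma$ are agnostically learnable from $(d/\veps)^{C\Gamma^2\veps^{-2}\log(1/\veps)}$ samples.
\end{enumerate}
\end{cor}

The Gaussian lower bounds of \cite{BK25} show that the exponent $1/\veps^2$ in (i), and hence in (a), cannot be improved.

\subsubsection{Boosting the R\'enyi order without a log-Sobolev target}

\paragraph{From mixing to dimension.}
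Let $P_t$ be the Langevin semigroup of a logconcave distribution $\pi$, with kernel $p_t$ relative to $\pi$. Lipschitz functions are close to the low frequencies of $P_t$. The number of low frequencies is controlled by $\int p_t(x,y)^2\,\D\pi(y)=\exp\Ren_2(\delta_xP_t\,\|\,\pi)$. We therefore need mixing from a \emph{point}, in the R\'enyi divergence of order \emph{two}, in time $O(\log d)$. A Wasserstein estimate leads directly only to order one, that is, to $\KL$.

\paragraph{Hypercontractivity along a trajectory (\S\ref{sec:hyper}).}
Kook and Vempala \cite{KV25} faced a similar loss of order in annealing. They proved that simultaneous heat flow raises the order: if $\nu$ satisfies a log-Sobolev inequality (LSI), then
\[
\Ren_{q}(\rho*\gamma_t\,\|\,\nu*\gamma_t)\leq\Ren_p(\rho\,\|\,\nu)\qquad\text{for}\quad\frac{q-1}{p-1}=1+\frac{t}{\clsi(\nu)}\,.
\]
Their proof differentiates in both time and order, and it balances the two derivatives with an LSI whose constant grows linearly along the flow. A general logconcave target satisfies no LSI. However, the law $\delta_xP_t$ does, with constant $2t$, and the same balancing works when the LSI belongs to the \emph{first} argument of the divergence.

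Below, $\pi\propto e^{-V}$ is \emph{regular} if $V$ is smooth and convex with bounded Hessian. None of our estimates depends on the Hessian bound.

\begin{thm}[Hypercontractivity along a trajectory]\label{thm:hyper}
Let $\pi$ be regular. For every $x\in\Rd$, $t>0$, and $q\geq1$,
\[
\Ren_q(\delta_xP_{qt}\,\|\,\pi)\leq\KL(\delta_xP_t\,\|\,\pi)\,.
\]
\end{thm}

In \S\ref{sec:typical} we bound the right-hand side for a random $x$, using only the Poincar\'e constant. Together, the two estimates give the following.

\begin{cor}[R\'enyi mixing from a typical point]\label{cor:typical}
Let $\pi$ be regular, $q\geq1$, and $t\geq2q\,\cpi(\pi)$. Then
\[
\int\Ren_q(\delta_xP_t\,\|\,\pi)\,\D\pi(x)\leq d\,\exp\Bigl(-\frac{t}{4q\,\cpi(\pi)}\Bigr)\,.
\]
\end{cor}

\subsubsection{Halfspaces under an unknown distribution}

\paragraph{Polynomial regression.}
Kalai, Klivans, Mansour, and Servedio \cite{KKMS08} learned halfspaces agnostically by $L^1$ polynomial regression. Under the Gaussian this takes time $d^{O(1/\veps^2)}$, which is optimal for statistical query algorithms \cite{DKPZ21}. Under logconcave distributions, the bound for this method is $d^{\,2^{\poly(1/\veps)}}$. Kane, Klivans, and Meka \cite{KKM13} treated functions of $m$ halfspaces, with an exponent that also grows at least exponentially in $m$. Polynomial time suffices for the weaker guarantee $O(\mathsf{opt})+\veps$ for one halfspace \cite{ABL17}. To our knowledge, the doubly exponential bound for $\mathsf{opt}+\veps$ has not been improved since \cite{KKMS08}.

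\paragraph{Finding the features from samples (\S\ref{sec:alg}).}
By Theorem~\ref{thm:approx}(b), the features needed for a Gaussian-type running time exist under every $\mu$. That theorem does not say how to compute them. For halfspaces we give a separate argument that constructs a larger feature space from unlabeled samples.

\begin{thm}[Agnostic learning of halfspaces]\label{thm:alg}
There is an algorithm with the following guarantee. Given $m\geq1$, $\veps\in(0,1/2)$, and samples of $(X,Y)\in\Rd\times\{\pm1\}$ whose $X$-marginal is an unknown logconcave distribution, it runs in time $d^{\poly(m/\veps)}$. With probability at least $2/3$, it outputs $h$ with $\err(h)\leq\mathsf{opt}+\veps$, where $\mathsf{opt}$ is the infimum of the error over all Boolean functions of $m$ halfspaces.
\end{thm}

The polynomial in the exponent has large degree, and we have not optimized it. We do not obtain the running time $d^{\widetilde O(1/\veps^2)}$ that Theorem~\ref{thm:approx}(b) suggests.

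\subsection{Preliminaries}

\paragraph{Notation.}
We assume $d\geq3$. The letter $C$ denotes universal constants, and $\gamma_t$ is the centered Gaussian with covariance $tI_d$. Logconcave distributions are non-degenerate, and we identify them with their densities. For $q>1$ we write $\Ren_q(\nu\,\|\,\pi)=\frac1{q-1}\log\int(\D\nu/\D\pi)^q\,\D\pi$, and $\Ren_1=\KL$. This is nondecreasing in $q$, and it tends to $\KL$ as $q\downarrow1$ if it is finite for some $q>1$. Running times are measured in the real-number model.

\paragraph{Functional inequalities.}
We write $\cpi(\pi)$ and $\clsi(\pi)$ for the best constants in
\[
\mathrm{Var}_\pi f\leq\cpi(\pi)\,\E_\pi|\nabla f|^2\,,\qquad\mathrm{Ent}_\pi(f^2)\leq2\clsi(\pi)\,\E_\pi|\nabla f|^2\,.
\]
We use the recently proved Kannan--Lov\'asz--Simonovits (KLS) conjecture \cite{BKL26,BaK26}: there is a universal $\ckls\geq1$ such that every logconcave $\mu$ satisfies
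\begin{equation}\label{eq:kls}
\cpi(\mu)\leq\ckls\,\norm{\cov\mu}\,.
\end{equation}
With the earlier bound $O(\log d)$ of \cite{Kla23} in place of $\ckls$, our proofs give the same results with an extra factor $\poly\log d$ in the exponents. We also use that a logconcave variable on $\R$ of variance $\sigma^2$ has density at most $1/\sigma$ and centered $L^k$-norm at most $Ck\sigma$ \cite{LV07}.

\paragraph{The Langevin semigroup.}
For regular $\pi\propto e^{-V}$, let $P_t=e^{tL}$ with $L=\Delta-\inner{\nabla V,\nabla}$. This is the semigroup of $\D X_t=-\nabla V(X_t)\,\D t+\sqrt2\,\D B_t$. Convexity of $V$ has four standard consequences, for all $t>0$:
\begin{align}
\clsi(\delta_xP_t)&\leq2t\,,\label{eq:local}\\
(P_tf(x))^p&\leq P_t(f^p)(y)\,\exp\Bigl(\frac{p\,|x-y|^2}{4(p-1)\,t}\Bigr)\qquad(f\geq0,\ p>1)\,,\label{eq:harnack}\\
\KL(\nu P_t\,\|\,\pi)&\leq W_2^2(\nu,\pi)/(4t)\,,\label{eq:reg}\\
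\norm{f-P_tf}_{L^1(\pi)}&\leq2\sqrt t\,\norm{\nabla f}_{L^1(\pi)}\,.\label{eq:ledoux}
\end{align}
See \cite[\S5.5--5.6]{BGL14} for the first two, \cite{BGL01} for the third, and \cite{Led04} for the fourth.

\paragraph{$L^1$ regression.}
The next lemma is the argument of \cite{KKMS08}, stated for a general feature space.

\begin{lem}\label{lem:regression}
Let $W$ be a space of functions of dimension $D$, and let $c:\Rd\to\{\pm1\}$ be within $\veps$ of $W$ in $L^1(\mu)$. From $O(D/\veps^2)$ examples, one linear program and a choice of threshold give $h$ with $\err(h)\leq\err(c)+C\veps$, with probability at least $0.9$.
\end{lem}

\begin{proof}
Let $\hat w\in W$ minimize the empirical mean of $|w(X)-Y|$. By Markov's inequality, with probability at least $0.95$ this minimum is at most twice the empirical error of $c$ plus $20\veps$. For $\theta$ uniform on $[-1,1]$, we have $\P_\theta(\sign(\hat w(x)-\theta)\neq y)\leq|\hat w(x)-y|/2$. So the best threshold has empirical error at most that of $c$ plus $10\veps$. The classifiers $\sign(w-\theta)$ have VC dimension at most $D+1$, and uniform convergence finishes the proof.
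\end{proof}

\section{Mixing from a typical point}\label{sec:typical}

In this section and the next, $\pi\propto e^{-V}$ is regular, $H=\nabla^2V$, and $\cpi=\cpi(\pi)$. We show that two copies of the diffusion driven by the same noise approach each other at rate $1/\cpi$ on average, even though $H$ may vanish on large regions.

\subsection{A spectral gap for vector fields}

\begin{lem}\label{lem:fields}
Every vector field $w$ in $H^1(\pi)$ satisfies
\[
\int|w|^2\,\D\pi\leq2\cpi\,\mathcal E(w)\,,\qquad\text{where}\quad\mathcal E(w):=\int\bigl(\norm{\nabla w}_\hs^2+\inner{Hw,w}\bigr)\,\D\pi\,.
\]
\end{lem}

\begin{proof}
By density, we may assume that $w$ is smooth with compact support. Let $a=\int w\,\D\pi$. The Poincar\'e inequality gives $\int|w-a|^2\,\D\pi\leq\cpi\,\mathcal E(w)$, so it remains to bound $|a|^2$.

Write $\Div_\pi w=\Div w-\inner{\nabla V,w}$. Integrating by parts twice,
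\[
\int(\Div_\pi w)^2\,\D\pi=\int\Bigl(\sum_{i,j}\partial_iw_j\,\partial_jw_i+\inner{Hw,w}\Bigr)\,\D\pi\leq\mathcal E(w)\,.
\]
Let $\ell$ be the affine function with gradient $a$ and $\pi$-mean zero. Then $\int\ell^2\,\D\pi\leq\cpi|a|^2$, and
\[
|a|^2=\int\inner{w,\nabla\ell}\,\D\pi=-\int\ell\,\Div_\pi w\,\D\pi\leq|a|\sqrt{\cpi\,\mathcal E(w)}\,.
\]
Thus $|a|^2\leq\cpi\,\mathcal E(w)$, and we add the two bounds.
\end{proof}

\subsection{Contraction of the stochastic flow}

For a fixed Brownian path, let $F_t(x)$ be the solution at time $t$ started at $x$. Its Jacobian $J_t=DF_t(x)$ solves $\dot J_t=-H(F_t(x))\,J_t$ with $J_0=I_d$.

\begin{lem}\label{lem:jacobian}
If $x\sim\pi$ is independent of the noise, then $\E\norm{J_t}_\hs^2\leq d\,e^{-t/(2\cpi)}$.
\end{lem}

\begin{proof}
For a matrix field $M$, let $\mathcal HM=HM+MH$ and $\mathcal S_tM(x)=\E[J_t^\T M(F_t(x))\,J_t]$. For a constant matrix $M$, we have $\frac{\D}{\D t}J_t^\T MJ_t=-J_t^\T(\mathcal HM)J_t$, where $H$ is evaluated at $F_t(x)$. Since $\mathcal H$ is a bounded symmetric multiplication operator, the Feynman--Kac formula gives $\mathcal S_t=e^{t(L-\mathcal H)}$ on $L^2(\pi;\R^{d\times d})$.

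The quadratic form of $\mathcal H-L$ is
\[
\int\bigl(\norm{\nabla M}_\hs^2+\tr(M^\T HM)+\tr(MHM^\T)\bigr)\,\D\pi\geq\frac1{2\cpi}\int\norm M_\hs^2\,\D\pi\,.
\]
Here we dropped the last term, which is nonnegative, and applied Lemma~\ref{lem:fields} to each column. Hence $\norm{\mathcal S_t}\leq e^{-t/(2\cpi)}$. Finally, $\E\norm{J_t}_\hs^2=\inner{I_d,\mathcal S_tI_d}_{L^2(\pi)}$, and $I_d$ has squared norm $d$.
\end{proof}

\begin{prop}\label{prop:kl}
For $t\geq\cpi$, we have $\int\KL(\delta_xP_{2t}\,\|\,\pi)\,\D\pi(x)\leq d\,e^{-t/(2\cpi)}$.
\end{prop}

\begin{proof}
Let $x,x'\sim\pi$ be independent. Given $x$, the pair $(F_t(x),F_t(x'))$ is a coupling of $\delta_xP_t$ and $\pi$. We condition on the noise and apply the Poincar\'e inequality to each coordinate of $F_t$. This gives
\[
\int W_2^2(\delta_xP_t,\pi)\,\D\pi(x)\leq\E|F_t(x)-F_t(x')|^2\leq2\cpi\,\E\norm{J_t}_\hs^2\,.
\]
The claim follows from Lemma~\ref{lem:jacobian} and from \eqref{eq:reg} with $\nu=\delta_xP_t$.
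\end{proof}

\section{Hypercontractivity along a trajectory}\label{sec:hyper}

We now raise the order from one to $q$, following the scheme of \cite[\S3]{KV25}. The change is in the order derivative, which we express as an entropy relative to the evolving law.

\begin{proof}[Proof of Theorem~\ref{thm:hyper}]
Let $\nu_t=\delta_xP_t$ and $r_t=\D\nu_t/\D\pi$, which is smooth and positive. For $p>1$, set
\[
\mathcal F(t,p)=\int r_t^p\,\D\pi\,,\qquad\mathcal G(t,p)=\frac{\log\mathcal F(t,p)}{p-1}=\Ren_p(\nu_t\,\|\,\pi)\,,\qquad\D Q=\frac{r_t^{p-1}}{\mathcal F(t,p)}\,\D\nu_t\,.
\]
Note that $Q$ is a probability measure.

We first check regularity. Divide \eqref{eq:harnack} by its exponential factor and integrate over $y\sim\pi$. This shows that $f\mapsto P_tf(x)$ is bounded on $L^p(\pi)$ for every $p>1$. By duality, $r_t\in L^p(\pi)$ for every finite $p$. We have $r_t=P_{t-s}r_s$, and a symmetric Markov semigroup is analytic on $L^p$ for $1<p<\infty$. So $t\mapsto r_t$ is continuously differentiable in each of these spaces, and $\mathcal F$ is $C^1$ on $(0,\infty)\times(1,\infty)$.

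For the time derivative,
\[
\partial_t\mathcal F=p\int r_t^{p-1}Lr_t\,\D\pi=-p\,(p-1)\int r_t^p\,|\nabla\log r_t|^2\,\D\pi\,.
\]
To justify the integration by parts, replace $r_t^{p-1}$ by the same power of $r_t$ clipped to $[1/n,n]$, and let $n\to\infty$. The left side converges by domination and the right side by monotonicity. Hence
\begin{equation}\label{eq:dt}
\partial_t\mathcal G=-p\,\E_Q|\nabla\log r_t|^2\,.
\end{equation}

For the order derivative,
\[
\partial_p\mathcal G=\frac{\E_Q\log r_t}{p-1}-\frac{\log\mathcal F}{(p-1)^2}=\frac{\KL(Q\,\|\,\nu_t)}{(p-1)^2}\,.
\]
By \eqref{eq:local}, $\KL(Q\,\|\,\nu_t)\leq t\,\E_Q|\nabla\log(\D Q/\D\nu_t)|^2=t\,(p-1)^2\,\E_Q|\nabla\log r_t|^2$. Therefore
\begin{equation}\label{eq:dp}
\partial_p\mathcal G\leq t\,\E_Q|\nabla\log r_t|^2\,.
\end{equation}

Combining \eqref{eq:dt} and \eqref{eq:dp} gives $t\,\partial_t\mathcal G+p\,\partial_p\mathcal G\leq0$. Thus $s\mapsto\mathcal G(st,sp)$ is nonincreasing on $[1,\infty)$. For every $p>1$, we obtain
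\[
\Ren_q(\nu_{qt}\,\|\,\pi)\leq\Ren_{qp}(\nu_{qt}\,\|\,\pi)\leq\Ren_p(\nu_t\,\|\,\pi)\,.
\]
Letting $p\downarrow1$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:typical}]
Write $t=2qs$ with $s\geq\cpi$. Theorem~\ref{thm:hyper} gives $\Ren_q(\delta_xP_t\,\|\,\pi)\leq\KL(\delta_xP_{2s}\,\|\,\pi)$. Integrate over $x$ and apply Proposition~\ref{prop:kl}.
\end{proof}

\section{Approximation at the Gaussian rate}\label{sec:approx}

\subsection{Counting low frequencies}

Let $\Pi_\lambda$ be the spectral projection of $-L$ onto $[0,\lambda]$. It can have infinite rank, since exponential tails produce continuous spectrum. After a small set is removed, it is close to an operator of low rank.

\begin{prop}\label{prop:count}
Let $\pi$ be regular with $\cpi(\pi)\leq2\ckls$, and let $\lambda\geq1$ and $\eta\in(0,1/2)$. There are a set $G$ with $\pi(G)\geq1-\eta$ and a space $W_0\subset L^2(\pi)$ of dimension at most $(d/\eta)^{C\lambda}$ such that
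\[
\dist_{L^2(\pi)}(\ind_G\,\Pi_\lambda f,W_0)\leq\eta\,\norm f_{L^2(\pi)}\qquad\text{for all }f\in L^2(\pi)\,.
\]
\end{prop}

\begin{proof}
Take $t=16\,\ckls\log(d/\eta)$ and $G=\{x:\Ren_2(\delta_xP_t\,\|\,\pi)\leq1\}$. By Corollary~\ref{cor:typical} with $q=2$ and Markov's inequality, $\pi(G^c)\leq\eta$. Moreover,
\[
\norm{\ind_GP_t}_\hs^2=\int_G\int p_t(x,y)^2\,\D\pi(y)\,\D\pi(x)\leq e\,.
\]
We factor $\ind_G\Pi_\lambda=(\ind_GP_t)(e^{-tL}\Pi_\lambda)$, where the second factor has operator norm at most $e^{\lambda t}$. Hence $\norm{\ind_G\Pi_\lambda}_\hs^2\leq e^{1+2\lambda t}$. So at most $e^{1+2\lambda t}/\eta^2$ singular values of $\ind_G\Pi_\lambda$ exceed $\eta$. Let $W_0$ be the span of the corresponding left singular functions.
\end{proof}

\subsection{Proofs of the approximation and learning bounds}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
It suffices to reach error $C\veps$, since we can then rescale $\veps$. The parameters $\lambda$ and $\eta$ are chosen below.

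Take $\delta\leq1/d$ so small that $\pi=\mu*\gamma_\delta$ satisfies $\int|\mu-\pi|\leq\eta$. Then $\pi$ is regular, with $H\preceq I_d/\delta$, and $\cpi(\pi)\leq2\ckls$ by \eqref{eq:kls}. Let $G$ and $W_0$ be as in Proposition~\ref{prop:count}, and set
\[
G'=G\cap\{\mu\leq2\pi\}\,,\qquad W=\ind_{G'}W_0+\R\,.
\]
We have $\mu(G^c)\leq2\eta$ and $\mu\{\mu>2\pi\}\leq2\int(\mu-\pi)_+\leq\eta$, so $\mu(G')\geq1-3\eta$.

(a) Let $f$ be $1$-Lipschitz. Since $W$ contains the constants, we may assume $\E_\mu f=0$. The Poincar\'e inequality gives $\norm f_{L^4(\mu)}\leq C$, and $\norm f_{L^2(\pi)}\leq\norm f_{L^2(\mu)}+\sqrt{\delta d}\leq C$. By the spectral theorem,
\[
\norm{f-\Pi_\lambda f}_{L^2(\pi)}^2\leq\lambda^{-1}\,\E_\pi|\nabla f|^2\leq\lambda^{-1}\,.
\]
Choose $w\in W_0$ within $C\eta$ of $\ind_G\Pi_\lambda f$. We use H\"older's inequality outside $G'$ and $\mu\leq2\pi$ on $G'$ to get
\[
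\norm{f-\ind_{G'}w}_{L^2(\mu)}\leq C\eta^{1/4}+\sqrt2\,(\lambda^{-1/2}+C\eta)\,.
\]
Take $\lambda=\veps^{-2}$ and $\eta=\veps^4$.

(b) Take $\eta=\veps$, $r=\veps/\Gamma$, and $\lambda=r^{-2}\log(1/\veps)$. Let
\[
f(x)=c(x)\,\min\bigl\{1,\ r^{-1}\dist(x,\{c\neq c(x)\})\bigr\}\,.
\]
This function is $r^{-1}$-Lipschitz, and it equals $c$ outside a band of $\mu$-measure at most $\veps$. The band has $\pi$-measure at most $2\veps$, so $\norm{\nabla f}_{L^1(\pi)}\leq2\veps/r$. For $g=P_{r^2}f$, the bound \eqref{eq:ledoux} and the spectral theorem give
\[
\norm{f-g}_{L^1(\pi)}\leq4\veps\,,\qquad\norm{g-\Pi_\lambda g}_{L^2(\pi)}\leq e^{-\lambda r^2}=\veps\,.
\]
Choose $w\in W_0$ within $\veps$ of $\ind_G\Pi_\lambda g$. Then
\[
\norm{c-\ind_{G'}w}_{L^1(\mu)}\leq\norm{c-f}_{L^1(\mu)}+3\veps+2\,\norm{\ind_G(f-w)}_{L^1(\pi)}\leq16\veps\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:learning}]
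(i) Every mean-zero $1$-Lipschitz function is within $\veps$ of the ball of radius $C$ in $W$. This ball has an $\veps$-net of size $(C/\veps)^{\dim W}$.

(ii) By \cite[Theorem 11.3]{GKKW02}, the least-squares estimator over a linear space $W$, truncated to $[-1,1]$, has risk at most
\[
C\,\frac{\dim W\cdot\log N}{N}+8\dist_{L^2(\mu)}(f,W)^2\,.
\]
Take $\veps^2=C'\log d/\log N$ with $C'$ a large constant. Then $\veps\geq d^{-1/2}$ and $\dim W\leq\sqrt N$, and the second term dominates.

(iii) Combine Theorem~\ref{thm:approx}(b) with Lemma~\ref{lem:regression}.
\end{proof}

\section{Agnostic learning under an unknown distribution}\label{sec:alg}

\paragraph{High-level idea.}
Polynomials of degree $k\asymp1/\veps^2$ approximate $\sign\inner{\theta,x}$ when the $k$-th moment of $\inner{\theta,X}$ is of Gaussian size. We compute a list of $d^{\poly(k)}$ vectors such that $\theta-e$ has this property for some $e$ in the list. We then expand in the variable $\inner{\theta-e,x}$ only, and keep the dependence on $\inner{e,x}$ exact.

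\paragraph{Setup.}
Using $\poly(d)$ samples, we first apply an affine map after which, with probability $0.99$,
\begin{equation}\label{eq:position}
|\E X|\leq1\,,\qquad\tfrac14I_d\preceq\cov X\preceq I_d\,.
\end{equation}
This preserves the class of halfspaces, and it gives $\cpi(\mu)\leq\ckls$.

For a symmetric tensor $T$ of order $j$, we write $T[u_1,\dots,u_r]$ for its contraction with $r$ vectors, and $T[u^r]$ if they all equal $u$. For $a+b=j$, the \emph{$(a,b)$-flattening} of $T$ is $T$ viewed as a $d^a\times d^b$ matrix. Let $\norm T_\fl$ be the largest operator norm of a flattening with $a,b\geq1$. Let
\[
\norm T_\circ=\sup_{|v|=1}\norm{T[v]}_\hs
\]
be the operator norm of the $(1,j-1)$-flattening. The cumulant tensors of $X$ are $\kappa_j=\nabla^j\Lambda(0)$, where $\Lambda(\xi)=\log\E e^{\inner{\xi,X}}$.

\subsection{Two tensor estimates}

\begin{lem}\label{lem:cumulant}
For every $j\geq2$, we have $\norm{\kappa_j}_\fl\leq(2j\sqrt{\ckls})^j$.
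\end{lem}

\begin{proof}
Define the symmetric Appell tensors $A_a(x)$ by
\[
e^{\inner{\xi,x}-\Lambda(\xi)}=\sum_{a\geq0}\frac{\inner{A_a(x),\xi^{\otimes a}}}{a!}\qquad\text{for small }\xi\,.
\]
Then $A_0=1$, and $\E A_a(X)=0$ for $a\geq1$. For a symmetric tensor $S$ of order $a$, we have $\partial_i\inner{A_a,S}=a\,\inner{A_{a-1},S[e_i]}$. Applying the Poincar\'e inequality $a$ times,
\[
\E\inner{A_a(X),S}^2\leq\ckls^a\,(a!)^2\,\norm S_\hs^2\,.
\]
Hence the $d^a\times d^b$ matrix $K_{ab}=\E[A_a\otimes A_b]/(a!\,b!)$ has operator norm at most $\ckls^{(a+b)/2}$.

Multiplying two generating functions and taking expectations gives
\[
\Lambda(\xi+\zeta)-\Lambda(\xi)-\Lambda(\zeta)=\log\Bigl(1+\sum_{a,b\geq1}\inner{\xi^{\otimes a},K_{ab}\,\zeta^{\otimes b}}\Bigr)\,.
\]
We compare the terms of bidegree $(a,b)$. On the left we have $\kappa_{a+b}[\xi^a,\zeta^b]/(a!\,b!)$. On the right we have a combination of the matrices $K_{a_1b_1}\otimes\cdots\otimes K_{a_sb_s}$, where $(a_i)$ and $(b_i)$ are compositions of $a$ and $b$. There are at most $2^{a+b}$ terms. Each has coefficient at most $1$ in absolute value and norm at most $\ckls^{(a+b)/2}$. Symmetrizing the two sides of a matrix does not increase its norm. So the $(a,b)$-flattening of $\kappa_j$ has norm at most $a!\,b!\,(2\sqrt{\ckls})^j$, and $a!\,b!\leq j^j$.
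\end{proof}

\begin{lem}\label{lem:chaos}
Let $T$ be a symmetric tensor of order $j\leq k$, and let $g_1,\dots,g_r$ be independent standard Gaussian vectors with $r\leq j-2$. Then
\[
\E\norm{T[g_1,\dots,g_r]}_\fl\leq\bigl(2k^{3/2}\sqrt{\log d}\bigr)^r\,\norm T_\fl\,.
\]
\end{lem}

\begin{proof}
By induction, it suffices to treat $r=1$. The $(a,b)$-flattening of $T[g]$ is a Gaussian series $\sum_ig^{(i)}M_i$, where $M_i$ is the $(a,b)$-flattening of $T[e_i]$. The quantities $\norm{\sum_iM_iM_i^\T}^{1/2}$ and $\norm{\sum_iM_i^\T M_i}^{1/2}$ are the norms of the $(a,b+1)$- and $(a+1,b)$-flattenings of $T$. By the matrix Gaussian series bound \cite[Theorem 4.1.1]{Tro15}, the expected norm of the series is at most
\[
\sqrt{2\log(d^a+d^b)}\,\norm T_\fl\leq\sqrt{2k\log d}\,\norm T_\fl\,.
\]
Now sum over the at most $k$ choices of $a$.
\end{proof}

\subsection{Listing the non-Gaussian directions}

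Fix $k\geq3$, $\rho\geq2$, and symmetric tensors $T_3,\dots,T_k$, where $T_j$ has order $j$ and $\norm{T_j}_\fl\leq1$. For a subspace $F$, let $P_F$ be the orthogonal projection onto $F$. Let $T_j^F$ be $T_j$ composed with $P_F$ in every slot, so that $\norm{T_j^F}_\fl\leq1$.

\paragraph{Algorithm.}
Set $\alpha=10^3k^4\rho^2\sqrt{\log d}$ and $D=\lceil400\rho^2\rceil$. We start with $F=\Rd$. One \emph{round} does the following.
\begin{enumerate}
\item Draw independent $z_1,\dots,z_k\sim\mathcal N(0,\alpha^{-2}I_d)$.
\item For all $3\leq j\leq k$ and $1\leq r\leq j-2$, form $\widehat M_{j,r}=T_j^F[z_1,\dots,z_r]$, viewed as a matrix with $d$ rows.
\item Let $U\subset F$ be the span of the top $D$ left singular vectors of all these matrices, omitting those with singular value zero. Replace $F$ by $F'=F\cap U^\perp$.
\end{enumerate}

\paragraph{The potential.}
Fix a unit vector $\theta$, unknown to the algorithm. For $u=P_F\theta$, define
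\[
\Phi(F)=\max\Bigl\{1,\ \max_{3\leq j\leq k,\ 0\leq r\leq j-2}\rho^r\,\norm{T_j^F[u^r]}_\circ\Bigr\}\,.
\]
Since $|u|\leq1$, we have $\Phi(F)\leq\rho^k$. Also, for $1\leq r\leq j-2$,
\begin{equation}\label{eq:hs}
\norm{T_j^F[u^r]}_\hs\leq\norm{T_j^F[u^{r-1}]}_\circ\leq\Phi(F)\,\rho^{1-r}\,.
\end{equation}
Call a round \emph{successful} if at least one of the following holds:
\begin{equation}\label{eq:success}
|P_{F'}\theta|^2\leq|P_F\theta|^2-(4k\rho)^{-2}\qquad\text{or}\qquad\Phi(F')\leq\max\{1,\Phi(F)/2\}\,.
\end{equation}

\begin{lem}\label{lem:round}
For every $F$, a round is successful with probability at least $\frac14e^{-k\alpha^2}$.
\end{lem}

\begin{proof}
Write $\Phi=\Phi(F)$ and $M_{j,r}=T_j^F[u^r]$. Let $\mathcal A$ be the event that
\[
\norm{\widehat M_{j,r}-M_{j,r}}_\circ\leq\Phi\rho^{-r}/20\qquad\text{for all }j,r\,.
\]
We first bound the probability of $\mathcal A$, and then show that $\mathcal A$ implies success.

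Suppose for a moment that $z_i=u+g_i/\alpha$, with independent standard Gaussians $g_i$. Expand $\widehat M_{j,r}$ multilinearly. A term with $s$ Gaussian arguments, where $1\leq s<r$, has expected squared Hilbert--Schmidt norm $\alpha^{-2s}\norm{T_j^F[u^{r-s}]}_\hs^2$. We bound it by \eqref{eq:hs}. For the term with $s=r$ we use Lemma~\ref{lem:chaos}. This gives
\[
\E\norm{\widehat M_{j,r}-M_{j,r}}_\circ\leq\Phi\rho^{1-r}\sum_{s\geq1}\Bigl(\frac{k\rho}\alpha\Bigr)^s+\Bigl(\frac{2k^{3/2}\sqrt{\log d}}\alpha\Bigr)^r\leq\frac{\Phi\rho^{-r}}{250k^2}\,.
\]
By Markov's inequality and a union bound over at most $k^2$ pairs, $\mathcal A$ has probability at least $1/2$ under this shifted law. The shifted law has $\Ren_2$-divergence $k\alpha^2|u|^2\leq k\alpha^2$ from the law used by the algorithm. By Cauchy--Schwarz, $\P(\mathcal A)\geq\frac14e^{-k\alpha^2}$.

Now assume $\mathcal A$. By \eqref{eq:hs}, the $(D+1)$-st singular value of $M_{j,r}$ is at most $\Phi\rho^{1-r}/\sqrt D\leq\Phi\rho^{-r}/20$. So that of $\widehat M_{j,r}$ is at most $\Phi\rho^{-r}/10$. Therefore every unit vector $v\in F'$ satisfies
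\[
\norm{M_{j,r}[v]}_\hs\leq\tfrac3{20}\,\Phi\rho^{-r}\,.
\]
Let $w=P_Uu$, so that $u':=P_{F'}\theta=u-w$. If $|w|\geq1/(4k\rho)$, the first alternative in \eqref{eq:success} holds. Otherwise we expand $(u-w)^{\otimes r}$. For $r\geq1$ and a unit vector $v\in F'$,
\begin{align*}
\norm{T_j^{F'}[(u')^r,v]}_\hs&\leq\norm{M_{j,r}[v]}_\hs+\sum_{s=1}^r\binom rs|w|^s\,\norm{T_j^F[u^{r-s}]}_\circ\\
&\leq\Phi\rho^{-r}\,\Bigl(\frac3{20}+(1+\rho|w|)^k-1\Bigr)\leq\frac{\Phi\rho^{-r}}2\,.
\end{align*}
The last step uses $(1+\rho|w|)^k\leq e^{1/4}$. The terms of $\Phi(F')$ with $r=0$ are at most $1$. So the second alternative holds.
\end{proof}

\begin{prop}[The list]\label{prop:list}
Let $X$ be logconcave and satisfy \eqref{eq:position}, and let $k\geq4$ be even. From unlabeled samples, in time $d^{\poly(k)}$, one can compute a list $\mathcal L\subset\Rd$ with the following property. For any fixed unit vectors $\theta_1,\dots,\theta_m$ with $m\leq k$, with probability at least $0.98$ there are $e_1',\dots,e_m'\in\mathcal L$ such that
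\[
\norm{\inner{\theta_i-e_i',X}}_{L^k}\leq C\sqrt k\qquad\text{for all }i\,.
\]
\end{prop}

\begin{proof}
We begin by estimating the cumulants. A monomial of degree at most $k$ in $X$ has second moment at most $(Ck)^{2k}$. Each entry of $\kappa_j$ is a fixed polynomial in the means of such monomials, with $k^{O(k)}$ terms and coefficients of size $k^{O(k)}$. By Chebyshev's inequality, $d^{\poly(k)}$ samples give symmetric estimates with
\[
\norm{\hat\kappa_j-\kappa_j}_\hs\leq\tfrac12k^{-k}\qquad(3\leq j\leq k)
\]
with probability $0.99$. Put $B=3k\sqrt{\ckls}$, $T_j=\hat\kappa_j/B^j$, and $\rho=2\sqrt k\,B^3$. By Lemma~\ref{lem:cumulant}, $\norm{T_j}_\fl\leq1$.

A \emph{run} starts from $F=\Rd$ and consists of $\lfloor(4k\rho)^2\rfloor+1$ blocks of $\lceil k\log_2\rho\rceil$ rounds each. After each round, we add to $\mathcal L$ a $(1/k)$-net of the unit ball of $F^\perp$. Since $\dim F^\perp\leq\poly(k)$, each net has size $2^{\poly(k)}$.

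Fix $\theta=\theta_i$. By Lemma~\ref{lem:round}, all rounds of a run are successful with probability $d^{-\poly(k)}$. So after $d^{\poly(k)}$ independent runs, with probability $0.99$ every $\theta_i$ has such a run. In that run, the first alternative in \eqref{eq:success} occurs at most $(4k\rho)^2$ times. Hence some block consists only of the second alternative, and it ends with $\Phi(F)=1$.

For this $F$ and $u=P_F\theta$, we have $|T_j[u^j]|\leq\norm{T_j^F[u^{j-2}]}_\circ\leq\rho^{2-j}$. Since $j\leq3(j-2)$ for $j\geq3$,
\[
|\kappa_j[u^j]|\leq B^j\rho^{2-j}+\tfrac12k^{-k}\leq k^{1-j/2}\,.
\]
The same bound holds for $j=2$ by \eqref{eq:position}. Let $Z=\inner{u,X-\E X}$. Then $\E Z^k/k!$ is the coefficient of $s^k$ in $\exp(\sum_{j=2}^k\kappa_j[u^j]\,s^j/j!)$. We replace the cumulants by their absolute values and evaluate at $s=\sqrt k$, obtaining
\[
\E Z^k\leq k!\,k^{-k/2}\exp\Bigl(k\sum_{j\geq2}\frac1{j!}\Bigr)\leq(e\sqrt k)^k\,.
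\]
Finally, $\theta-u$ lies in the unit ball of $F^\perp$, so it is within $1/k$ of some $e'\in\mathcal L$. Hence $\norm{\inner{\theta-e',X}}_{L^k}\leq\norm Z_{L^k}+C\leq C\sqrt k$.
\end{proof}

\subsection{The learning algorithm}

Let $R=m/\veps$, and let $k$ be the least even integer above $C_0R^2m^2$, where $C_0$ is a large constant. Let $S$ be a random variable with density proportional to $(\sin s/s)^4$, and define
\[
\psi(s)=\E\sign(s+4S/R)\,.
\]
Then $|\psi|\leq1$, and the Fourier transform of $\psi$ is supported in $[-R,R]$.

The algorithm computes the list $\mathcal L$ of Proposition~\ref{prop:list}. It then runs the regression of Lemma~\ref{lem:regression} over the span $W$ of all functions
\[
x\mapsto p(x)\prod_{i=1}^m\psi_i(\inner{e_i',x})\,,
\]
where $p$ is a monomial of degree less than $k$, each $e_i'\in\mathcal L$, and each $\psi_i\in\{1,\psi,\psi',\dots,\psi^{(k-1)}\}$. There are $d^{\poly(m/\veps)}$ such functions, which gives the running time.

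\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Let $c(x)=\phi\bigl((\sign(\inner{\theta_i,x}-b_i))_{i\leq m}\bigr)$ have error at most $\mathsf{opt}+\veps$, where $|\theta_i|=1$ and $\phi:\{\pm1\}^m\to\{\pm1\}$. We show that $c$ is within $C\veps$ of $W$ in $L^1(\mu)$.

By Chebyshev's inequality, clipping each $b_i$ to $[-\sqrt k,\sqrt k]$ changes $c$ on a set of measure at most $\veps$. So we may assume $|b_i|\leq\sqrt k$. Extend $\phi$ multilinearly to $[-1,1]^m$, where it is bounded by $1$ and $1$-Lipschitz in each variable. Let
\[
\tilde c(x)=\phi\bigl((\psi(\inner{\theta_i,x}-b_i))_{i\leq m}\bigr)\,.
\]
Each $\inner{\theta_i,X}$ has density at most $2$, and $\E|S|<\infty$. Therefore
\[
\norm{c-\tilde c}_{L^1(\mu)}\leq\sum_{i=1}^m2\,\P\bigl(|\inner{\theta_i,X}-b_i|\leq4|S|/R\bigr)\leq\frac{Cm}R=C\veps\,.
\]

Take $e_i'$ from Proposition~\ref{prop:list}, and set $v_i(x)=\inner{\theta_i-e_i',x}-b_i$. Then $\norm{v_i}_{L^k(\mu)}\leq C\sqrt k$. For fixed $x$, consider
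\[
\chi_x(s)=\phi\bigl((\psi(\inner{e_i',x}+s\,v_i(x)))_{i\leq m}\bigr)\,,\qquad s\in\R\,.
\]
We have $\chi_x(1)=\tilde c(x)$ and $|\chi_x|\leq1$. As $\phi$ is multilinear, $\chi_x$ has frequencies at most $R\sum_i|v_i(x)|$ in absolute value. By Bernstein's inequality, $|\chi_x^{(k)}|\leq(R\sum_i|v_i(x)|)^k$.

By the Leibniz rule, the function $w(x)=\sum_{j<k}\chi_x^{(j)}(0)/j!$ belongs to $W$. Taylor's theorem and Minkowski's inequality give
\[
\norm{\tilde c-w}_{L^1(\mu)}\leq\frac{(CRm\sqrt k)^k}{k!}\leq\Bigl(\frac{eCRm}{\sqrt k}\Bigr)^k\leq2^{-k}\leq\veps\,,
\]
provided $C_0$ is large enough. Lemma~\ref{lem:regression} now yields $\err(h)\leq\mathsf{opt}+C\veps$. The total failure probability is at most $0.01+0.02+0.1<1/3$, and rescaling $\veps$ completes the proof.
\end{proof}

\appendix

\section{Related work}

\subsection{Semigroup methods}
Letting an exponent move along a semigroup goes back to Gross \cite{Gro75}. The version with an evolving measure and a growing LSI constant is the one we take from \cite{KV25}. Theorem~\ref{thm:hyper} is also closely related to the local hypercontractive inequalities of Bakry, Bolley, and Gentil \cite{BBG12}. The form $\mathcal E$ in Lemma~\ref{lem:fields} is that of Helffer and Sj\"ostrand \cite{HS94}. Counting eigenvalues through heat kernel bounds is classical, and E.~Milman \cite{Mil18} combined it with hypercontractivity. Smoothing before truncating, as in Theorem~\ref{thm:approx}(b), was used for $L^1$ approximation on the hypercube in \cite{FKV20} and under the Gaussian in \cite{PSW26}.

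\subsection{Tensor methods in learning}
Bun and Steinke \cite{BS15} showed that polynomial approximation of halfspaces fails altogether for tails slightly heavier than exponential. Iterating a Poincar\'e inequality to control moment tensors appears in \cite{KSS18}, and Appell polynomials appear in recent work on the KLS conjecture \cite{BaK26}. Contracting a tensor with a random vector that happens to correlate with a hidden direction is a device from tensor decomposition \cite{MSS16}. Singular vectors of flattened tensors were used to reduce the dimension in Gaussian agnostic learning in \cite{DKKTZ21}. There the tensors come from the labels, whereas ours depend only on the covariates.

\end{document}
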